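\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Blue}{Blue}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\title[Rankin-type bounds for van der Waerden numbers]{Rankin-type lower bounds for off-diagonal van der Waerden numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

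\begin{abstract}
Work of Green, Hunter and Cao shows that the two-color van der Waerden number $w(\ell,k)$ is at least $\exp(c(\log k)^2)$ for every $\ell\ge3$. We show that the exponent $2$ can be replaced by one that tends to infinity with $\ell$: for fixed $\ell$ and large $k$, we have $w(\ell,k)\ge \exp\big((\log k)^{\frac12+\frac14\log_2\ell}\big)$. The exponent cannot be raised by a factor of four without improving the exponent in Rankin's construction of progression-free sets. The proof replaces the torus rotations of earlier colorings by bracket polynomials whose carries have low rank.
\end{abstract}

\maketitle

\section{Introduction}

For $\ell,k\ge 3$, the van der Waerden number $w(\ell,k)$ is the least $N$ such that every blue-red coloring of $[N]=\{1,\dots,N\}$ has a blue arithmetic progression of length $\ell$ (an \emph{$\ell$-AP}) or a red $k$-AP. We study its growth when $\ell$ is fixed and $k\to\infty$.

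Li and Shu \cite{lishu} proved that $w(\ell,k)\gg_\ell (k/\log k)^{\ell-1}$, and Guo and Warnke \cite{guo} gained a logarithmic factor. Green \cite{green} discovered that even $w(3,k)$ grows faster than any polynomial. Hunter \cite{hunter} improved Green's bound to $k^{c\log k/\log\log k}$, and Cao \cite{cao} recently removed the $\log\log k$. Thus
\begin{equation}\label{known}
w(\ell,k)\ge w(3,k)\ge \exp\big(c(\log k)^2\big).
\end{equation}
To our knowledge, no larger power of $\log k$ appears in the literature for any fixed $\ell$. (The recent superexponential bounds of \cite{foxhunter,openaivdw} concern the diagonal problem.)

Upper bounds come from Szemer\'edi's theorem, since a coloring with no red $k$-AP has at least $\lfloor N/k\rfloor$ blue points. Raghavan's refinement \cite{raghavan} of the Kelley--Meka theorem \cite{km} gives $w(3,k)\le \exp((\log k)^{6+o(1)})$. The preprint \cite{openaiap} announces quasipolynomial bounds for progressions of every length, and such bounds give $w(\ell,k)\le\exp((\log k)^{C_\ell})$.

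The question behind \cite{green,hunter} is how much this density argument loses. Can a set that meets every $k$-AP avoid short progressions about as well as an unrestricted set of density $1/k$? For $\ell=3$, the bound \eqref{known} matches Behrend's construction \cite{behrend}. For longer progressions, however, Rankin \cite{rankin} found $\ell$-AP-free subsets of $[N]$ of density $1/k$ with $N$ as large as
\begin{equation}\label{rankinbound}
\exp\big(c_\ell(\log k)^{\lceil\log_2\ell\rceil}\big).
\end{equation}
We show that van der Waerden numbers exhibit the same phenomenon.

\begin{thm}\label{main}
Fix $\ell\ge4$. For all sufficiently large $k$,
\[
w(\ell,k)\ge\exp\Big((\log k)^{\frac12+\frac14\log_2\ell}\Big).
\]
\end{thm}

\begin{rmk}
An exponent larger than $\lceil\log_2\ell\rceil$ in Theorem~\ref{main} would improve the exponent in \eqref{rankinbound}. As far as we know this has not been done for any $\ell$; see \cite{obryant,ehps} for lower-order improvements. So if Rankin's exponent has the right order of growth in $\ell$, then so does ours. Unconditionally, Theorem~\ref{main} and \cite{km} show that for every $A$ there is an $\ell$ with $\log w(\ell,k)\ge(\log w(3,k))^A$ for all large $k$.
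\end{rmk}

Our blue sets avoid more than complete progressions.

\begin{thm}\label{strong}
Fix positive integers $J$ and $\ell$. Let $k$ be sufficiently large, and let
\[
N\le\exp\left(\frac{(\log k)^{1+J/2}}{(\log\log k)^{4J}}\right).
\]
Then there is a subset of $[N]$ that meets every $k$-AP in $[N]$ and contains fewer than $4^J$ terms of each $\ell$-AP.
\end{thm}

Theorem~\ref{main} follows by taking $J=\lfloor\log_4\ell\rfloor$ and coloring this set blue, since then $4^J\le \ell$ and $1+J/2>\frac12+\frac14\log_2\ell$. We do not claim that the constant $\frac14$ is optimal. The argument improves on \eqref{known} for $\ell\ge47$ (see Remark~\ref{small}), and says nothing new about $w(3,k)$.

\subsection{Sketch}

This subsection is informal, and is not used in the proofs.

\subsubsection{The obstacle}

The colorings of \cite{green,hunter,cao} send $n$ to $n\theta$ in a torus $\T^D$, select a sparse family of small regions, and keep one thin annulus in each region. Hunter's insight, which we also rely on, is to choose the annuli independently. It is then enough for each long progression to visit many regions.

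The regions have total measure exponentially small in $D$, so one needs $D\ll\log k$. On the other hand, Dirichlet's theorem supplies $d\le k^{O(D)}$ such that the image of a $k$-AP with difference $d$ hardly moves. These two constraints stop the method at $N=k^{O(\log k)}$. Rankin's sets do not help directly. His construction begins by discarding most of a torus in order to prevent carries, and the discarded part contains long progressions.

\subsubsection{The construction}

We allow carries, and arrange that they do little damage. In place of $n\mapsto n\theta$ we use boundedly many maps $F$ into a torus $\T^B$, where $B$ is a little larger than $D$ and $D$ is roughly $\sqrt{\log k}$. Each coordinate of $F$ is computed by a \emph{chain}, which takes fractional parts $O(D)$ times. These are bracket polynomials, of the kind related to nilmanifolds in \cite{bl,gtz}, but we need none of that theory.

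The $B$ coordinates come from the same chain run on different inputs. For this reason, the total effect of the carries lies in one of a limited number of subtori of dimension $O(D)$. So $F$ satisfies the linear identities of a polynomial, up to an error in a very small subset of $\T^B$. We cut $\T^B$ into cells, mark a sparse random set of cells, and keep one randomly chosen Rankin set over each marked cell. The identities force all but a few blue terms of a short progression into one cell, where Rankin's argument applies.

\subsubsection{Why long progressions are hit}

The main task is to make sure that, along every long progression, at least one of the maps visits many cells. Rankin's iteration spreads a number over $D$ coordinates and takes the sum of their squares. This divides the number of digits by about $D$ and doubles the degree. We imitate it inside a chain, using a quadratic form $\varphi$ and an integer vector $\theta$ with $\varphi(\theta)=0$. If $x$ is a small lift of $z\theta$, then two multiplications by $z$ simulate one multiplication by $\varphi(x)$, up to an error that the next step of the chain cancels exactly.

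A form with a null vector cannot be definite. Ours is a sum of squares apart from two coordinates, and we control these two by separate recursive calls. Each level of the recursion multiplies $\log N$ by about $D$, and costs a factor of $4$ in $\ell$.

\subsection{Outline}

Section~\ref{setup} introduces chains and the random coloring, and reduces Theorem~\ref{strong} to one proposition for each color. Blue progressions are treated in Section~\ref{bluesec}. Section~\ref{diosec} provides a diophantine lemma, which is the base of the recursion in Section~\ref{chainsec}. Red progressions are treated in Section~\ref{redsec}. The appendices prove the standard facts that we use: a version of Rankin's construction, and two Fourier estimates.

\subsection{Definitions}

Let $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. For a real vector or matrix $x$, we write $|x|$ for the largest absolute value of an entry. A \emph{lift} of a point of $\T^n$ is a preimage in $\R^n$, and the \emph{standard lift} is the one in $(-1/2,1/2]^n$. For $x\in\T^n$ we put $\|x\|=|\tilde x|$, where $\tilde x$ is the standard lift. The symbol $\equiv$ denotes congruence modulo $1$ in each coordinate. Progressions have positive common difference.

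For distinct integers $t_0,\dots,t_{s+1}$ there are nonzero integers $\kappa_0,\dots,\kappa_{s+1}$ such that
\begin{equation}\label{divided}
\sum_{i=0}^{s+1}\kappa_iP(t_i)=0\qquad\text{for all }P\in\R[t]\text{ with }\deg P\le s.
\end{equation}
To obtain them, clear denominators in the numbers $\prod_{j\ne i}(t_i-t_j)^{-1}$.

\section{Setup}\label{setup}

Fix $J$ and $\ell$, and let $D$ be a large integer. Asymptotic notation refers to $D\to\infty$, and implied constants and $o(1)$ terms depend only on $J$ and $\ell$. Put
\[
\lambda=\lceil\log D\rceil,\quad m=D+2,\quad B=D\lambda^3,\quad Q=2^B,\quad Y=Q^B,\quad K=Y^\lambda,\quad L=K^\lambda.
\]
The purpose of these choices is that
\begin{equation}\label{hierarchy}
\exp(O(DB\log D))=Y^{o(1)},\qquad Y=K^{o(1)},\qquad K=L^{o(1)}.
\end{equation}
For integers $j\ge0$ and $\nu\ge1$, define $L_{j,\nu}=L^{(D/100)^j/\nu^4}$. Then
\begin{equation}\label{levels}
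L_{0,\nu}\le L,\qquad L_{j+1,\nu}=L_{j,\nu}^{D/100},\qquad L_{j,2\nu}=L_{j,\nu}^{1/16}.
\end{equation}
If $j\ge1$ and $\nu=O(1)$, then $L_{j,\nu}$ exceeds every fixed power of $L$. We will color $[N]$ with no red $X$-AP, where
\[
X=K^{4^J+2},\qquad N=\lfloor L_{J,1}^{1/3}\rfloor .
\]
Note that
\begin{equation}\label{sizes}
\log Y\asymp D^2\lambda^6,\qquad \log X\asymp D^2\lambda^7,\qquad \log N\asymp D^{J+2}\lambda^8.
\end{equation}

\subsection{Cells and errors}

Divide $\T^B$ into a grid of $Y$ half-open cubes of side $1/Q$, called \emph{cells}. For a positive integer $C$, let
\[
\cE_C=\big\{Aw+\varepsilon:\ A\in\Z^{B\times CD},\ |A|\le D^C,\ w\in\T^{CD},\ \varepsilon\in\T^B,\ \|\varepsilon\|\le C/Q\big\}.
\]
For $v,v'\in\T^B$, write $v\approx v'$ if $v-v'\in\cE_C$ for some $C=O(1)$. For example, this holds when $v$ and $v'$ lie in the same cell. Since $\cE_C\pm\cE_{C'}\subset\cE_{C+C'}$, we may add or subtract $O(1)$ such relations.

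\begin{lem}\label{errors}
If $C=O(1)$, then each translate of $\cE_C$ meets at most $Y^{o(1)}$ cells.
\end{lem}

\begin{proof}
There are at most $(3D^C)^{CDB}$ choices of $A$. Rounding the coordinates of $w$ to multiples of $1/(CD^{C+1}Q)$ moves $Aw$ by at most $1/Q$, and leaves $(CD^{C+1}Q)^{CD}$ choices of $w$. So the translate is covered by $\exp(O(DB\log D))$ cubes of side $O(1/Q)$. Each of these meets $\exp(O(B))$ cells. Now use \eqref{hierarchy}.
\end{proof}

\subsection{Chains}

\begin{dfn}
A \emph{chain of degree $s\ge1$} is a list
\[
\cC=(b_0,a_1,b_1,\dots,a_{s-1},b_{s-1},a_s),
\]
where $b_0\in\Z^B$, $a_s\in\Z$, and for $1\le r<s$ the vectors $a_r,b_r\in\Z^m$ satisfy $a_r\cdot b_r=0$.

A \emph{run} of $\cC$ at $z\in\T$ consists of integers $u_0,\dots,u_{s-1}$ and vectors $y_1,\dots,y_{s-1}\in\R^m$ such that
\[
y_r\equiv u_{r-1}z\,a_r,\qquad u_r=b_r\cdot y_r\qquad(1\le r<s).
\]
Its \emph{input} is $u_0$, its \emph{output} is $u_{s-1}z\,a_s\in\T$, and its \emph{height} is $\max_r|y_r|$ (or $0$ if $s=1$).
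\end{dfn}

Because $a_r\cdot b_r=0$, the number $b_r\cdot y_r$ is an integer for every lift $y_r$ of $u_{r-1}za_r$. So we may start from any input and choose the lifts freely. The \emph{standard run} always uses the standard lift.

Write $b_0=(b_{0,1},\dots,b_{0,B})$. Define $F_\cC:\T\to\T^B$ by letting the $i$th coordinate of $F_\cC(z)$ be the output of the standard run at $z$ with input $b_{0,i}$. In degree $1$ this is the linear map $z\mapsto za_1b_0$. More generally, let $\Out_H(\cC,z)$ be the set of $v\in\T^B$ such that, for every $i\in[B]$, some run at $z$ with input $b_{0,i}$ and height at most $H$ has output $v_i$.

The next lemma says that the choice of lifts hardly matters. Its bound does not depend on the entries of the chain, which will be enormous.

\begin{lem}\label{lifts}
Let $\cC$ have degree $s=O(1)$, and let $H=O(1)$. Then $v\approx F_\cC(z)$ for every $z\in\T$ and every $v\in\Out_H(\cC,z)$.
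\end{lem}

\begin{proof}
The runs at $z$ form an additive group, on which the input and the output are homomorphisms. For $1\le r<s$ and $j\in[m]$, let $\rho_{r,j}$ be the run with input $0$ in which $y_1=\dots=y_{r-1}=0$, the vector $y_r$ is the $j$th unit vector, and all later lifts are standard. It has height $1$.

Suppose that a run has input $0$ and $y_1=\dots=y_{r-1}=0$. Then $u_{r-1}=0$, so $y_r\in\Z^m$. Subtracting $\sum_j(y_r)_j\rho_{r,j}$ makes $y_r$ vanish as well, and multiplies the height by at most $m+1$. Doing this for $r=1,\dots,s-1$ leaves the zero run. Hence every run with input $0$ and height at most $H+1$ is an integer combination of the $\rho_{r,j}$, with coefficients of absolute value at most $(H+1)(m+1)^s=D^{O(1)}$.

For each $i$, apply this to the difference between the run giving $v_i$ and the standard run with the same input. The runs $\rho_{r,j}$ do not depend on $i$. So $v-F_\cC(z)=Aw$, where $w\in\T^{(s-1)m}$ lists their outputs and $A$ is an integer matrix with $|A|\le D^{O(1)}$.
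\end{proof}

It follows that $F_\cC$ behaves like a polynomial of degree $s$.

\begin{lem}\label{poly}
Let $\cC$ have degree $s$. Suppose that $p_1,\dots,p_t\in\Z^n$ and $\kappa_1,\dots,\kappa_t\in\Z$ satisfy $\sum_j\kappa_jP(p_j)=0$ for every real polynomial $P$ in $n$ variables of degree at most $s$. Suppose also that $s$, $n$, $t$ and all $|p_j|$, $|\kappa_j|$ are $O(1)$. Then, for every affine map $Z:\Z^n\to\T$,
\[
\sum_j\kappa_jF_\cC(Z(p_j))\approx0.
\]
\end{lem}

\begin{proof}
Lift $Z$ to a real polynomial of degree at most $1$. Fix $i\in[B]$, and let $U_0$ be the constant polynomial $b_{0,i}$. Suppose that $1\le r<s$, and that $U_{r-1}$ has integer coefficients and degree at most $r-1$. Let $V_r$ be the $\R^m$-valued polynomial obtained from $U_{r-1}Za_r$ by reducing every coefficient modulo $\Z^m$ into $(-1/2,1/2]^m$. Put $U_r=b_r\cdot V_r$. This has degree at most $r$, and its coefficients are integers because $a_r\cdot b_r=0$.

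Evaluating the $U_r$ and $V_r$ at $p_j$ gives a run at $Z(p_j)$ with input $b_{0,i}$ and height $O(1)$. Its output is the value at $p_j$ of the polynomial $U_{s-1}Za_s$, which has degree at most $s$. Doing this for all $i$, we obtain points $v^{(j)}\in\Out_{O(1)}(\cC,Z(p_j))$ with $\sum_j\kappa_jv^{(j)}=0$. Now apply Lemma~\ref{lifts}.
\end{proof}

\subsection{The random coloring}

Let $g=2^{\lceil J/2\rceil}$. Apply Lemma~\ref{rankin} with $i=\lceil J/2\rceil+1$ and $s=1$. This partitions $[N]$ into classes $R_1,\dots,R_M$, none of which contains more than $g$ terms of an $\ell$-AP. Since $i\ge2$ and $2i\ge J+2$, the estimates \eqref{sizes} give $\log M\ll D^2\lambda^4$. Hence $M=Y^{o(1)}$. Put $R_0=\emptyset$.

In Section~\ref{chainsec} we construct a family $\cF$ of chains, each of degree at most $2^{J-1}$, such that
\begin{equation}\label{budget}
\sum_{\cC\in\cF}(\deg\cC+g)<4^J.
\end{equation}
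For $\cC\in\cF$ and $n\in[N]$, let $c_\cC(n)$ be the cell containing $F_\cC(n/N^2)$.

Let $\eta=2^{-J-2}$. Independently for each $\cC\in\cF$ and each cell $c$, choose $\psi_\cC(c)\in\{0,1,\dots,M\}$ at random, giving each nonzero value probability $Y^{-1+\eta}$. Define
\[
\Blue_\cC=\{n\in[N]:\ n\in R_{\psi_\cC(c_\cC(n))}\},\qquad \Blue=\bigcup_{\cC\in\cF}\Blue_\cC.
\]
The rest of $[N]$ is red.

\begin{prp}\label{blue}
Let $\cC\in\cF$. With probability $1-o(1)$, no $\ell$-AP has more than $\deg\cC+g$ terms in $\Blue_\cC$.
\end{prp}

\begin{prp}\label{red}
With probability $1-o(1)$, every $X$-AP in $[N]$ meets $\Blue$.
\end{prp}

\begin{proof}[Proof of Theorem~\ref{strong} from Propositions~\ref{blue} and~\ref{red}]
Given a large $k$, let $D$ be the largest integer for which $X\le k$. By \eqref{sizes}, we have $\log k\asymp D^2\lambda^7$ and $\lambda\asymp\log\log k$. Therefore
\[
\log N\asymp(\log k)^{1+J/2}(\log\log k)^{1-7J/2},
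\]
so our $N$ exceeds the bound in the theorem. By the two propositions and \eqref{budget}, there is an outcome in which $\Blue$ meets every $k$-AP in $[N]$ and contains fewer than $4^J$ terms of each $\ell$-AP. Both properties pass to initial segments of $[N]$.
\end{proof}

\section{Blue APs}\label{bluesec}

The only property of $\cC$ used in this section is the bound on its degree.

\begin{proof}[Proof of Proposition~\ref{blue}]
Let $s=\deg\cC\le2^{J-1}$. Call a cell $c$ \emph{marked} if $\psi_\cC(c)\ne0$. The cells are marked independently, each with probability $MY^{-1+\eta}=Y^{-1+\eta+o(1)}$.

Call a tuple of cells $(c_0,\dots,c_{s+1})$ \emph{dangerous} if $c_0\notin\{c_1,\dots,c_{s+1}\}$ and some $\ell$-AP has distinct terms $n_0,\dots,n_{s+1}\in[N]$ with $c_\cC(n_i)=c_i$ for all $i$. We claim that any $c_1,\dots,c_{s+1}$ extend to at most $Y^{o(1)}$ dangerous tuples.

Write $n_i=n+t_id$, where the $t_i\in\{0,\dots,\ell-1\}$ are distinct. There are $O(1)$ choices of the $t_i$, so we may fix them, together with nonzero integers $\kappa_i=O(1)$ as in \eqref{divided}. By Lemma~\ref{poly},
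\[
\kappa_0F_\cC(n_0/N^2)\approx-\sum_{i=1}^{s+1}\kappa_iF_\cC(n_i/N^2).
\]
On the right we may replace each value of $F_\cC$ by the center of the cell $c_i$. Lemma~\ref{errors} then confines the left side to $Y^{o(1)}$ cells. The preimage of a cell under multiplication by $\kappa_0$ meets at most $(2|\kappa_0|)^B=Y^{o(1)}$ cells. This proves the claim.

For $1\le r\le s+1$, it follows that there are at most $Y^{r+o(1)}$ dangerous tuples in which $c_1,\dots,c_{s+1}$ take exactly $r$ distinct values. Such a tuple involves $r+1$ distinct cells. So the expected number of dangerous tuples with all cells marked is at most
\[
\sum_{r=1}^{s+1}Y^{r+(r+1)(-1+\eta)+o(1)}\le Y^{-1+(s+2)\eta+o(1)}=o(1).
\]

Suppose that there are no such tuples, and consider an $\ell$-AP with a term $n_0\in\Blue_\cC$. Every element $n$ of $\Blue_\cC$ has $c_\cC(n)$ marked. Hence at most $s$ terms $n\in\Blue_\cC$ of the progression have $c_\cC(n)\ne c_\cC(n_0)$. The terms $n\in\Blue_\cC$ with $c_\cC(n)=c_\cC(n_0)$ all lie in one class $R_j$, so there are at most $g$ of them.
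\end{proof}

\section{Diophantine conditions}\label{diosec}

Call $\zeta\in\T^B$ \emph{diophantine} if there is a set $I\subset[B]$ of size at least $(1-1/\lambda)B$ such that
\begin{equation}\label{dio}
\|q\,\xi\cdot\zeta\|>2K^{-1/2}
\end{equation}
for all integers $1\le q\le K^{1/8}$ and all nonzero $\xi\in\Z^B$ that are supported on $I$ and have $|\xi|\le Q^2$.

The following proposition plays the role of \cite[Section~7]{green} and \cite[Section~4]{hunter}, and is proved by a similar union bound.

\begin{prp}\label{code}
There is a matrix $\Gamma\in\Z^{B\times m}$ with $|\Gamma|\le L^3$ such that, for every $x\in\T^m$, either $\Gamma x$ is diophantine or $\|qx\|\le L^{-2}$ for some $q\in[K]$.
\end{prp}

\begin{proof}
Choose the entries of $\Gamma$ independently and uniformly from $[L^3]$. Let $\mathcal N$ be the set of $x'\in(L^{-4}\Z/\Z)^m$ such that $\|qx'\|\ge\frac12L^{-2}$ for all $q\in[K]$.

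Fix $x'\in\mathcal N$, and let $\gamma$ be a row of $\Gamma$. For an integer $n$ with $1\le|n|\le K$, summing a geometric series in a suitable coordinate gives
\[
|\E\, e(n\gamma\cdot x')|\le\frac1{2L^3\|nx'\|}\le\frac1L.
\]
By Lemma~\ref{fejer} in dimension one, with $H=\lfloor K^{1/2}/6\rfloor$, we deduce that
\begin{equation}\label{anti}
\mathbb P\big(\|n\gamma\cdot x'-y\|\le3K^{-1/2}\big)\ll K^{-1/2}\qquad(1\le|n|\le K^{1/2},\ y\in\T).
\end{equation}

Call $i\in[B]$ \emph{resonant} for $x'$ if $\|q\,\xi\cdot\Gamma x'\|\le3K^{-1/2}$ for some $1\le q\le K^{1/8}$ and some $\xi\in\Z^B$ with $|\xi|\le Q^2$ whose last nonzero coordinate is $\xi_i$. This event depends only on the first $i$ rows of $\Gamma$. There are at most $K^{1/8}(3Q^2)^B=K^{1/8+o(1)}$ pairs $(q,\xi)$, and each has $1\le |q\xi_i|\le K^{1/2}$. So by \eqref{anti}, whatever the first $i-1$ rows are, $i$ is resonant with conditional probability at most $K^{-1/4}$.

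The probability that some $x'\in\mathcal N$ has more than $B/\lambda$ resonant indices is therefore at most
\[
L^{4m}\,2^BK^{-B/(4\lambda)}=2^BK^{4m\lambda-D\lambda^2/4}<1.
\]
Fix a $\Gamma$ for which this does not happen.

Now let $x\in\T^m$ satisfy $\|qx\|>L^{-2}$ for all $q\in[K]$. Choose $x'\in(L^{-4}\Z/\Z)^m$ with $\|x-x'\|\le L^{-4}$. Then $x'\in\mathcal N$. For all $q\le K^{1/8}$ and $|\xi|\le Q^2$ we have
\[
\|q\,\xi\cdot\Gamma(x-x')\|\le K^{1/8}BQ^2mL^{-1}\le K^{-1/2}.
\]
Hence $\zeta=\Gamma x$ satisfies \eqref{dio}, with $I$ the set of indices that are not resonant for $x'$.
\end{proof}

We fix this matrix $\Gamma$ from now on.

\section{Constructing the chains}\label{chainsec}

We want enough chains that, for each common difference, one of them looks like a monomial with a diophantine coefficient.

\begin{dfn}
Let $\nu$ be a positive integer. A chain $\cC$ of degree $s$ is \emph{$\nu$-active} at $z\in\T$ if there is a diophantine $\zeta\in\T^B$ such that, for every integer $0\le t\le K^{2\nu}$, some $v\in\Out_s(\cC,tz)$ satisfies $\|v-t^s\zeta\|\le s/K$.
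\end{dfn}

We keep track of two measures of a chain. Its \emph{size} $|\cC|$ is the largest absolute value of any of its entries. Its \emph{links} are the pairs $(b_{r-1},a_r)$ for $r\in[s]$, and its \emph{waist} is
\[
\tau(\cC)=\max\Big(1,\ \max_{r\in[s]}\min(|b_{r-1}|,|a_r|)\Big).
\]
The recursion works because the waist can be kept far smaller than the size.

\subsection{Two operations}

\begin{lem}\label{dilate}
For every chain $\cC$ and positive integer $n$, there is a chain $n*\cC$ with the same degree and waist as $\cC$, and with size at most $n|\cC|$, which is $\nu$-active at $z$ whenever $\cC$ is $\nu$-active at $nz$.
\end{lem}

\begin{proof}
In each link, multiply the member of larger norm by $n$, breaking ties arbitrarily. This preserves the waist and the relations $a_r\cdot b_r=0$. Take a run of $\cC$ at $nz$ whose input is the $i$th coordinate of the first vector. If we keep the same $y_r$ and use the $i$th input of the new chain, then every product $u_{r-1}a_r$ is multiplied by $n$. So we obtain a run of $n*\cC$ at $z$ with the same height and output. Thus $\Out_H(\cC,nz)\subset\Out_H(n*\cC,z)$ for all $z$ and $H$, which suffices.
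\end{proof}

The second operation is the heart of the proof. Index the coordinates of $\R^m$ by $0,\dots,D+1$, and put
\begin{align*}
\varphi(x)&=x_1^2+\dots+x_D^2-x_0x_{D+1},\\
\langle x,y\rangle&=\varphi(x+y)-\varphi(x)-\varphi(y)=2\sum_{i=1}^Dx_iy_i-x_0y_{D+1}-x_{D+1}y_0.
\end{align*}
For an integer $G\ge2$, define
\begin{equation}\label{theta}
\Theta=\sum_{i=1}^DG^{2i},\qquad\theta=(1,G,\dots,G^D,\Theta),\qquad\theta^*=(-\Theta,2G,\dots,2G^D,-1).
\end{equation}
Then $\varphi(\theta)=0$ and $\theta^*\cdot y=\langle\theta,y\rangle$. In particular $\theta\cdot\theta^*=0$. Also $|\theta|=|\theta^*|=\Theta$.

The next identity is a relative of the bracket identities used, for example, in \cite{gtz}.

\begin{lem}\label{identity}
Let $z\in\T$ and $u\in\Z$. Let $x$ be a lift of $z\theta$, and let $p$ be a lift of $uz\theta$. Then $\theta^*\cdot p\in\Z$, and
\[
(\theta^*\cdot p)\,z\equiv\langle x,p\rangle-u\,\varphi(x).
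\]
\end{lem}

\begin{proof}
Integrality follows from $\theta\cdot\theta^*=0$. Regard $z$ as a real number, and write $z\theta=n+x$ with $n\in\Z^m$. Since $0=\varphi(n+x)=\varphi(n)+\langle n,x\rangle+\varphi(x)$, we have $\langle n,x\rangle\equiv-\varphi(x)$. As $p-ux\in\Z^m$, it follows that
\[
z\langle\theta,p\rangle=\langle n,p\rangle+\langle x,p\rangle\equiv u\langle n,x\rangle+\langle x,p\rangle\equiv\langle x,p\rangle-u\,\varphi(x).\qedhere
\]
\end{proof}

Let $\cC$ be a chain of degree $s$. For $r\in[s]$, put $\epsilon_r=1$ if $|b_{r-1}|\le|a_r|$, and $\epsilon_r=-1$ otherwise. Inserting $\theta,\epsilon_r\theta^*$ in the middle of the $r$th link, for every $r$, gives
\[
\cC[\theta]=(b_0,\ \theta,\epsilon_1\theta^*,\ a_1,b_1,\ \theta,\epsilon_2\theta^*,\ \dots,\ a_{s-1},b_{s-1},\ \theta,\epsilon_s\theta^*,\ a_s).
\]
This is a chain of degree $2s$. Each of its links contains a member of $\cC$, so
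\begin{equation}\label{doubledsize}
|\cC[\theta]|=\max(|\cC|,\Theta),\qquad\tau(\cC[\theta])\le\max(1,|\cC|).
\end{equation}

\begin{lem}\label{double}
Let $\cC$ have degree $s$, and let $x$ be a lift of $z\theta$ with $ms\,\tau(\cC)|x|\le K^{-2\nu-1}$. If $\cC$ is $2\nu$-active at $\varphi(x)\bmod1$, then $\cC[\theta]$ is $\nu$-active at $z$.
\end{lem}

\begin{proof}
Write $\tau=\tau(\cC)$. We first show that if $x$ is any lift of $z\theta$ with $ms\tau|x|\le1/K$, then
\begin{equation}\label{simulate}
\text{each point of }\Out_s(\cC,\varphi(x))\text{ is within }1/K\text{ of a point of }\Out_{2s}(\cC[\theta],z).
\end{equation}

Take a run $(u_r,y_r)$ of $\cC$ at $\varphi(x)$, with input $b_{0,i}$ and height at most $s$. For each $r\in[s]$ we choose a lift $p_r$ of $u_{r-1}z\theta$ and a real number $\delta_r$ such that
\begin{equation}\label{step}
|p_r|\le1,\qquad|\delta_ra_r|\le1/K,\qquad(\epsilon_r\theta^*\cdot p_r)\,z\equiv u_{r-1}\varphi(x)-\delta_r.
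\end{equation}

If $\epsilon_r=1$, then $|b_{r-1}|\le\tau$, so $|u_{r-1}|\le ms\tau$. Take $p_r=u_{r-1}x$ and $\delta_r=0$. Since $\langle x,p_r\rangle=2u_{r-1}\varphi(x)$, Lemma~\ref{identity} gives \eqref{step}.

If $\epsilon_r=-1$, then $|a_r|\le\tau$. Take $p_r$ to be the standard lift, and put $\delta_r=\langle x,p_r\rangle$. Then $|\delta_r|\le m|x|$, and Lemma~\ref{identity} again gives \eqref{step}.

Now run $\cC[\theta]$ at $z$ with input $u_0$. Suppose that we arrive at the $r$th inserted pair holding the integer $u_{r-1}$. We use the lift $p_r$, and obtain the integer $\epsilon_r\theta^*\cdot p_r$. If $r<s$, then by \eqref{step} we may take $y_r-\delta_ra_r$ as the next lift. The next integer is
\[
b_r\cdot(y_r-\delta_ra_r)=u_r,
\]
so the error has disappeared. If $r=s$, the output is $u_{s-1}\varphi(x)a_s-\delta_sa_s$. This run has height at most $s+1\le2s$, and its output is within $1/K$ of the original one. This proves \eqref{simulate}.

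Finally, let $\zeta$ witness that $\cC$ is $2\nu$-active at $\varphi(x)$, and let $0\le t\le K^{2\nu}$. Since $t^2\le K^{4\nu}$ and $\varphi(tx)=t^2\varphi(x)$, some point of $\Out_s(\cC,\varphi(tx))$ is within $s/K$ of $t^{2s}\zeta$. Apply \eqref{simulate} to $tz$ and the lift $tx$. We obtain a point of $\Out_{2s}(\cC[\theta],tz)$ within $2s/K$ of $t^{2s}\zeta$.
\end{proof}

\subsection{The recursion}

We define families $\cF_{j,\nu}$ for integers $-1\le j\le J$ and $1\le\nu\le2^{J-j}$. Let $\cF_{-1,\nu}=\cF_{0,\nu}=\emptyset$. For $j\ge1$, put
\[
G=\lceil L_{j,\nu}^{1/D}\rceil=\lceil L_{j-1,\nu}^{1/100}\rceil,
\]
take $\Theta$ and $\theta$ from \eqref{theta}, and let
\[
\cF_{j,\nu}=\{(\Gamma\theta,1)\}\ \cup\ \cF_{j-1,\nu}\ \cup\ \{\Theta*\cC:\cC\in\cF_{j-2,\nu}\}\ \cup\ \{\cC[\theta]:\cC\in\cF_{j-1,2\nu}\}.
\]
Here $(\Gamma\theta,1)$ is a chain of degree $1$ and waist $1$. The family used in Section~\ref{setup} is $\cF=\cF_{J,1}$.

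\begin{lem}\label{count}
Every chain in $\cF_{j,\nu}$ has degree at most $2^{j-1}$ and size at most $L_{j,\nu}^4$. Moreover, \eqref{budget} holds.
\end{lem}

\begin{proof}
The degree bound is immediate by induction. For the size, note that
\[
\Theta\le2G^{2D}\le2\cdot4^DL_{j,\nu}^2\le L_{j,\nu}^3.
\]
So $|\Gamma\theta|\le mL^3\Theta\le L_{j,\nu}^4$. By induction, the chains $\Theta*\cC$ have size at most $\Theta L_{j-2,\nu}^4\le L_{j,\nu}^4$. The remaining chains are covered by induction and \eqref{doubledsize}.

The number of chains in $\cF_{j,\nu}$ is at most $P_j$, and the sum of their degrees is at most $S_j$, where $P_j=S_j=0$ for $j\le0$ and
\begin{equation}\label{recurrences}
P_j=1+2P_{j-1}+P_{j-2},\qquad S_j=1+3S_{j-1}+S_{j-2}.
\end{equation}
Induction gives $P_j\le\frac32(\frac52)^{j-1}-\frac12$ and $S_j\le4^{j-1}$ for $j\ge1$. Since $g\le2(\sqrt2)^{J-1}$ and $\frac52\sqrt2<4$, we have $gP_J<3\cdot4^{J-1}$. Hence $S_J+gP_J<4^J$.
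\end{proof}

\begin{rmk}\label{small}
The number $4^J$ in Theorem~\ref{strong} may therefore be replaced by $S_J+gP_J+1$. By \eqref{recurrences}, this equals $47$ for $J=3$ and $128$ for $J=4$. For example, $w(128,k)\ge\exp((\log k)^{3-o(1)})$.
\end{rmk}

The bounds on the waist in the next statement are there to carry the induction.

\begin{prp}\label{dichotomy}
Let $1\le j\le J$ and $1\le\nu\le2^{J-j}$. For every $z\in\T$ there is a positive integer $q\le K^{4^j}$ such that at least one of the following holds.
\begin{enumerate}
\item[(a)] We have $\|q^\nu z\|\le1/L_{j,\nu}$.
\item[(b)] Some $\cC\in\cF_{j,\nu}$ is $\nu$-active at $q^\nu z$, and satisfies $\tau(\cC)^3\le L_{j-1,\nu}$ and $\tau(\cC)^3\|q^\nu z\|\le1$.
\end{enumerate}
\end{prp}

\begin{proof}
We use induction on $j$. Let $G,\Theta,\theta$ be as in the definition of $\cF_{j,\nu}$.

To \emph{rescale by $q$} means to replace $z$ by $q^\nu z$. We rescale at most once in each of Steps 1--4, by integers at most $K$, $K^{4^{j-1}}$, $K^{4^{j-2}}$ and $K^{4^{j-1}}$ respectively, and only in Step 1 if $j=1$. The product of these integers is at most $K^{4^j}$, and is the $q$ of the statement. We stop as soon as (b) holds.

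Throughout, $z$ denotes the current value, and $x$ denotes the standard lift of $z\theta$. Rescaling increases norms by a factor of at most $K^{O(1)}=L^{o(1)}$. The estimates \eqref{xsmall}--\eqref{xlast} below are stated with enough slack to survive all later rescalings.

\smallskip
\emph{Step 1: making $x$ small.} If $\Gamma(z\theta)$ is diophantine, then $(\Gamma\theta,1)$ is $\nu$-active at $z$, and (b) holds. Otherwise Proposition~\ref{code} gives $q\le K$ with $\|qz\theta\|\le L^{-2}$. Rescale by $q$. From now on,
\begin{equation}\label{xsmall}
|x|\le1/L,
\end{equation}
and a later rescaling by $q'$ multiplies the real vector $x$ by exactly $(q')^\nu$. If $j=1$, then $|x|<1/(2G)$, and we go to Step 5. So assume that $j\ge2$.

\smallskip
\emph{Step 2: the coordinate $x_0$.} Apply the case $(j-1,\nu)$ to $z$, and rescale by the resulting $q$. Alternative (b) for $(j-1,\nu)$ implies (b) for $(j,\nu)$. So we may assume that
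\begin{equation}\label{xfirst}
|x_0|=\|z\|\le L^{o(1)}/L_{j-1,\nu}.
\end{equation}

\smallskip
\emph{Step 3: the coordinate $x_{D+1}$.} We may also assume that
\begin{equation}\label{xlast}
|x_{D+1}|=\|\Theta z\|\le L^{o(1)}/L_{j-2,\nu}.
\end{equation}
For $j=2$ this follows from \eqref{xsmall}. For $j\ge3$, apply the case $(j-2,\nu)$ to $\Theta z$, and rescale. Alternative (a) gives \eqref{xlast}. Otherwise some $\cC\in\cF_{j-2,\nu}$ with $\tau(\cC)^3\le L_{j-3,\nu}$ is $\nu$-active at $\Theta z$. Then $\Theta*\cC$ satisfies (b), by Lemma~\ref{dilate} and \eqref{xfirst}.

\smallskip
\emph{Step 4: the other coordinates.} Apply the case $(j-1,2\nu)$ to $\varphi(x)\bmod1$, and rescale by the resulting $q$. This multiplies $\varphi(x)$ by $q^{2\nu}$, so the conclusion applies to the new value of $\varphi(x)$. By \eqref{xsmall} we have $\|\varphi(x)\|=|\varphi(x)|$, and
\begin{equation}\label{positive}
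x_1^2+\dots+x_D^2=\varphi(x)+x_0x_{D+1}\le|\varphi(x)|+|x_0|.
\end{equation}

Suppose first that we obtain alternative (b). Then some $\cC\in\cF_{j-1,2\nu}$ is $2\nu$-active at $\varphi(x)$, and its waist $\tau$ satisfies $\tau^3\le L_{j-2,2\nu}\le L_{j-2,\nu}$ and $\tau^3|\varphi(x)|\le1$. By \eqref{xfirst}, \eqref{xlast} and \eqref{positive}, we get $\tau^3|x|^2\le L^{o(1)}$. Together with \eqref{xsmall}, this gives
\[
(\tau|x|)^3\le L^{-1+o(1)}.
\]
Since $K=L^{o(1)}$, Lemma~\ref{double} applies, and $\cC[\theta]$ is $\nu$-active at $z$. By \eqref{doubledsize}, Lemma~\ref{count} and \eqref{levels},
\[
\tau(\cC[\theta])^3\le L_{j-1,2\nu}^{12}=L_{j-1,\nu}^{3/4}.
\]
In view of \eqref{xfirst}, the chain $\cC[\theta]$ satisfies (b).

Otherwise $|\varphi(x)|\le1/L_{j-1,2\nu}=L_{j-1,\nu}^{-1/16}$. Then \eqref{xfirst} and \eqref{positive} give
\[
|x_i|\le2L_{j-1,\nu}^{-1/32}<\frac1{2G}\qquad(0\le i\le D).
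\]

\smallskip
\emph{Step 5: conclusion.} We now know that $|x_i|<1/(2G)$ for $0\le i\le D$. For $0\le i<D$, the numbers $x_{i+1}$ and $Gx_i$ are congruent modulo $1$ and lie in $(-1/2,1/2)$, so they are equal. Hence $\|z\|=|x_0|=G^{-D}|x_D|\le1/L_{j,\nu}$, which is (a).
\end{proof}

\section{Red APs}\label{redsec}

Activity describes a chain only along a progression that starts at $0$. Along a translate of that progression, $F_\cC$ need not be close to any polynomial. Its highest derivative is still under control, and this turns out to be enough.

\begin{prp}\label{many}
Let $\cC$ have degree $s=O(1)$ and be $1$-active at $z$. Then, for every $z_0\in\T$, the points $F_\cC(z_0+tz)$ with $t\in\{0,\dots,sK\}$ meet at least $Y^{1-o(1)}$ cells.
\end{prp}

\begin{proof}
Write $F=F_\cC$, and let $Y'$ be the number of cells met. Let $\zeta$ be the diophantine point in the definition of activity, with index set $I$. Since $s/K\le1/Q$, Lemma~\ref{lifts} gives $F(tz)\approx t^s\zeta$ for $0\le t\le sK$.

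Let $h\in[K]^s$. For $\omega\in\{0,1\}^s$, put $\sgn(\omega)=(-1)^{s-\omega_1-\dots-\omega_s}$. The alternating sum over $\{0,1\}^{s+1}$ annihilates every polynomial of degree at most $s$. So Lemma~\ref{poly}, applied to $Z(\omega_0,\omega)=\omega_0z_0+(\omega\cdot h)z$, gives
\begin{equation}\label{derivative}
\sum_\omega\sgn(\omega)F\big(z_0+(\omega\cdot h)z\big)\approx\sum_\omega\sgn(\omega)F\big((\omega\cdot h)z\big)\approx s!\,h_1\cdots h_s\,\zeta.
\end{equation}

Classify the tuples $h\in[K]^s$ according to the cells containing $F(z_0+(\omega\cdot h)z)$ for all $\omega\ne(1,\dots,1)$. Let $\mathcal H$ be a largest class, so that $\mathcal H$ has density at least $Y^{-2^s}$ in $[K]^s$. Each of these $\omega$ has a zero coordinate. Therefore the indicator function of $\mathcal H$ is a product $f_1\cdots f_s$, where $f_i:[K]^s\to\{0,1\}$ does not depend on $h_i$.

Choose $h\in\mathcal H$ uniformly at random, and put $\mathbf y=s!\,h_1\cdots h_s\,\zeta$. On the left of \eqref{derivative}, one term lies in one of $Y'$ cells, and all the others lie in prescribed cells. So $\mathbf y$ always lies in one of $Y'$ translates of $\cE_C$, for some $C=O(1)$. By Lemma~\ref{errors}, it is supported on at most $Y'Y^{o(1)}$ cells.

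On the other hand, let $\xi\in\Z^B$ be supported on $I$, with $0<|\xi|<Q$. Since $|s!\,\xi|\le Q^2$, condition \eqref{dio} allows us to apply Lemma~\ref{weyl} with $\alpha=s!\,\xi\cdot\zeta$. Using $Y=K^{o(1)}$, we obtain
\[
|\E\,e(\xi\cdot\mathbf y)|\le Y^{2^s}K^{-2^{-s-4}}\le(2Q)^{-B}.
\]
Apply Lemma~\ref{fejer} to the coordinates of $\mathbf y$ in $I$. It shows that $\mathbf y$ lies in any given cell with probability at most $2(3/Q)^{(1-1/\lambda)B}=Y^{-1+o(1)}$. Comparing this with the size of the support gives $Y'\ge Y^{1-o(1)}$.
\end{proof}

We finish with the independence argument of \cite[Section~5]{hunter}.

\begin{proof}[Proof of Proposition~\ref{red}]
Let $P\subset[N]$ be an $X$-AP with first term $n_0$ and difference $d$. Apply Proposition~\ref{dichotomy} with $j=J$, $\nu=1$ and $z=d/N^2$. The resulting $q\le K^{4^J}$ satisfies $1\le qd\le N^2/2$, so
\[
\|qz\|\ge N^{-2}>1/L_{J,1}.
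\]
Thus (a) fails, and some $\cC\in\cF$ is $1$-active at $qd/N^2$. Let $s$ be its degree.

Since $sKq<X$, the integers $n_0+tqd$ with $0\le t\le sK$ belong to $P$. By Proposition~\ref{many}, we can choose $Y^{1-o(1)}$ of them for which the cells $c_\cC(n)$ are distinct. This choice does not involve $\psi_\cC$. The chosen integers therefore lie in $\Blue_\cC$ independently, each with probability $Y^{-1+\eta}$. Hence
\[
\mathbb P(P\cap\Blue=\emptyset)\le\exp\big(-Y^{\eta-o(1)}\big)\le N^{-3},
\]
where we used $\log N=D^{O(1)}$. There are at most $N^2$ progressions $P$, so a union bound completes the proof.
\end{proof}

\appendix

\section{Rankin's partition}

The following is Rankin's argument \cite{rankin} (see also \cite{labalacey,obryant}), arranged so that it applies to arbitrary subsets of a progression.

\begin{lem}\label{rankin}
Fix positive integers $\ell,i,s$. For every $N\ge2$, the set $\{0,\dots,N\}$ has a partition into $\exp(O_{\ell,i,s}((\log N)^{1/i}))$ classes with the following property. If $P\in\R[t]$ has degree at most $s$, and maps a set $T\subset\{0,\dots,\ell-1\}$ of more than $2^{i-1}s$ elements into one class, then $P$ is constant.
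\end{lem}

\begin{proof}
We use induction on $i$. For $i=1$, take the partition into singletons.

Let $i\ge2$, and put $R=\lceil(\log N)^{1/i}\rceil$ and $b=\lceil(N+1)^{1/R}\rceil$. Write each $n\in\{0,\dots,N\}$ in base $b$, with digits $d_0(n),\dots,d_{R-1}(n)$. Let $\sigma(n)=\sum_rd_r(n)^2$. This is at most $N'=Rb^2$, and $\log N'\ll(\log N)^{(i-1)/i}$. Take the partition of $\{0,\dots,N'\}$ given by the case $(i-1,2s)$.

For each set of $s+2$ points of $\{0,\dots,\ell-1\}$, fix a relation \eqref{divided}. Let $C$ be a positive integer that bounds $\sum_j|\kappa_j|$ in all of them. Classify $n$ by the class of $\sigma(n)$ and by the integers $\lfloor Cd_r(n)/b\rfloor$ for $0\le r<R$. This gives $\exp(O((\log N)^{1/i}))$ classes.

Suppose that $P$ and $T$ are as in the statement. Take distinct $t_0,\dots,t_{s+1}\in T$, and put $\Delta_r=\sum_j\kappa_jd_r(P(t_j))$. For fixed $r$, these digits differ from one another by less than $b/C$. As $\sum_j\kappa_j=0$, we get $|\Delta_r|<b$. Also $\sum_r\Delta_rb^r=\sum_j\kappa_jP(t_j)=0$. Considering the least $r$ with $\Delta_r\ne0$ shows that all the $\Delta_r$ vanish.

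This holds for any $s+2$ points of $T$, and the $\kappa_j$ are nonzero. Hence $t\mapsto d_r(P(t))$ agrees on $T$ with a real polynomial $P_r$ of degree at most $s$. The polynomial $\sum_rP_r^2$ has degree at most $2s$, and maps $T$ into one class of the partition of $\{0,\dots,N'\}$. By induction it is constant. So every $P_r$ is bounded on $\R$, and is therefore constant. Thus $P$ is constant on $T$, and hence constant.
\end{proof}

\section{Fourier analysis}

\begin{lem}\label{fejer}
Let $H,n$ be positive integers, and let $\mathbf y$ be a random element of $\T^n$. Suppose that $|\E\,e(\xi\cdot\mathbf y)|\le(2H)^{-n}$ for all $\xi\in\Z^n$ with $0<|\xi|<H$. Then $\mathbf y$ lies in any given closed axis-parallel cube of side $1/H$ with probability at most $2(3/H)^n$.
\end{lem}

\begin{proof}
The Fej\'er kernel
\[
\Phi(x)=\sum_{|j|<H}\Big(1-\frac{|j|}H\Big)e(jx)=\frac{\sin^2\pi Hx}{H\sin^2\pi x}
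\]
is nonnegative, and is at least $4H/\pi^2\ge H/3$ when $\|x\|\le1/(2H)$. Let $c$ be the center of the cube. Expanding the product and using the hypothesis gives $\E\prod_i\Phi(\mathbf y_i-c_i)\le2$. Now apply Markov's inequality.
\end{proof}

The last lemma combines Weyl's method with the Cauchy--Schwarz argument of Babai, Nisan and Szegedy \cite{bns} for cylinder intersections.

\begin{lem}\label{weyl}
Fix $s\ge1$, and let $K$ be sufficiently large. Suppose that $\alpha\in\T$ satisfies $\|q\alpha\|>2K^{-1/2}$ for all integers $1\le q\le K^{1/8}$. For $i\in[s]$, let $f_i:[K]^s\to\{0,1\}$ be a function that does not depend on the $i$th coordinate. Then
\[
\big|\E_{h\in[K]^s}\,f_1(h)\cdots f_s(h)\,e(\alpha h_1\cdots h_s)\big|\le K^{-2^{-s-4}}.
\]
\end{lem}

\begin{proof}
Apply the Cauchy--Schwarz inequality $s$ times, duplicating $h_i$ and removing $f_i$ at the $i$th step. This bounds the $2^s$th power of the left side by
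\[
\E_{h,h'\in[K]^s}\,e\Big(\alpha\prod_{i=1}^s(h_i-h_i')\Big)=\E_n\big|\E_{t\in[K]}\,e(\alpha nt)\big|^2.
\]
Here $n$ is the random integer $\prod_{i<s}(h_i-h_i')$, which equals $1$ when $s=1$.

The squared average is at most $1/K$ unless $\|n\alpha\|\le K^{-1/2}$. By hypothesis, distinct integers with this property are more than $K^{1/8}$ apart. One of them is $0$, so at most $2K^{s-1-1/8}$ of them satisfy $0<|n|\le K^{s-1}$. By the divisor bound, $n$ takes any given nonzero value with probability at most $K^{-(s-1)+o(1)}$. It vanishes with probability at most $s/K$. The displayed expression is therefore at most $K^{-1/8+o(1)}\le K^{-1/16}$.
\end{proof}

\end{document}
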